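# Soliton blow-ups at every singularity of Lagrangian mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish two theorems.

**(a)** Let a compact Lagrangian in a Calabi–Yau or Kähler–Einstein manifold of any dimension flow by mean curvature to a finite time singularity. At every singular point, some sequence of rescalings converges smoothly to a non-flat shrinker, special Lagrangian or translator in $\mathbb C^m$. If the flow is graded, the limit is a special Lagrangian or a translator.

**(b)** In any dimension and codimension, a non-flat ancient mean curvature flow with bounded curvature and area ratios has a shrinker or translator as a limit, unless its curvature concentrates along rescalings that become stationary.

Part (a) assumes nothing about Maslov class, symplectic periods, embeddedness, density or tangent flows. The proofs combine an isoperimetric estimate for the level sets of the Lagrangian angle with a monotonicity formula that has one centre on each sheet of the flow.

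**Contents.** 1. Introduction. 2. Mean curvature flow. 3. Lagrangian mean curvature flow. 4. Blow-up theorems.

## 1. Introduction

Our aim is the pair of theorems below. The terminology is fixed in §2–§3, and the proofs are completed in §4.6.

**Theorem 1.1.** *Let $X$ be a Kähler–Einstein manifold of complex dimension $m\ge1$, for example a Calabi–Yau $m$-fold. Let $F:L\times[0,T)\to X$, with $T<\infty$, be a mean curvature flow of compact immersed Lagrangians. Suppose the second fundamental form is unbounded in every neighbourhood of $x_0\in X$.*

*Then there are points $(p_i,t_i)$ with $F(p_i,t_i)\to x_0$ and $t_i\to T$, and factors $\lambda_i\to\infty$, such that the rescalings by $\lambda_i$ about $(p_i,t_i)$ converge in the pointed $C^\infty$ sense. The limit is the flow of a connected, non-flat, properly immersed Lagrangian in $\mathbb C^m$ with bounded area ratios, which is a shrinker, a special Lagrangian, or a translator.*

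*If $X$ is Calabi–Yau and $L$ is graded, the limit is a special Lagrangian or a translator.*

**Theorem 1.2.** *Let $\mathcal L$ be a non-flat ancient mean curvature flow in $\mathbb R^n$, of any codimension, with bounded curvature and bounded area ratios. Then at least one of the following holds:*

- **(i)** *some limit flow of $\mathcal L$ is a non-flat shrinker or a translator;*
- **(ii)** *along some sequence of rescalings of $\mathcal L$, we have $H\to0$ in $L^2_{\rm loc}(\mathbb R^n\times\mathbb R)$, while $|A|\to\infty$ at the spacetime origin.*

*If $\mathcal L$ is Lagrangian in $\mathbb C^m$, then (ii) can be replaced by the statement that some limit flow is a smooth, non-flat special Lagrangian.*

**Remark 1.3.** Imagi, Joyce and Oliveira dos Santos [9] classified the exact special Lagrangians and expanders asymptotic to two transverse planes. Li and Wang [12] have since removed exactness and smoothness in the special Lagrangian case. Such classifications describe the flow only if its singularities are modelled on solitons. This is expected in [9, §3.4], and Joyce's programme [10, §3.3] predicts special Lagrangian and translator models for graded flows.

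Neves [17] proved that tangent flows of graded flows are unions of special Lagrangian cones. These can be unions of planes, so the singularity must be studied at smaller scales. The closest earlier results are these.

- Lotay, Schulze and Székelyhidi [14], building on [11], treat rational, almost calibrated flows in $\mathbb C^2$ with entropy less than 3. They show that every Type II blow-up is a special Lagrangian or a translator.
- For exact or rational graded flows with a tangent flow consisting of two transverse planes, Lawlor neck blow-ups are obtained in [15, 13, 2].
- For exact graded flows, Li and Székelyhidi [13] obtain a special Lagrangian current as a blow-up when a tangent flow is an integrable, multiplicity one cone with smooth link.

The case $m=1$ goes back to Altschuler [1]. The analogue for mean convex hypersurfaces [7] uses Hamilton's Harnack inequality [5], which has no known counterpart here.

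Theorem 1.1 produces a sequence of rescalings, and does not describe the flow at all times near $T$. The passage to a limit flow in Theorem 1.2 is necessary already for curves [3].

Here is the method. Suppose a Lagrangian ancient flow has no soliton limit.

- **(A)** Replace it by a limit flow of least density. Around any point, Huisken's monotone quantity is then almost constant at all scales well above the curvature scale.
- **(B)** In a spacetime region where $\iint|H|^2$ is small, the Lagrangian angle $\theta$ concentrates on a finite set. Using (A) and the absence of translators, show that this set does not drift as the scale decreases.
- **(C)** Deduce that the points where $\theta$ lies well between these values can be covered efficiently by parabolic balls. An isoperimetric estimate then rules out such points. This gives an $\epsilon$-regularity theorem: where $\iint|H|^2$ is small, the curvature is bounded.
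- **(D)** Conclude that the far past consists of $N$ nearly flat sheets. Put one Gaussian centre on each sheet, and interpolate to a common centre where the sheets meet.
- **(E)** The resulting integral tends to $N$ at both ends of time, so its total dissipation is at most the interpolation error. In the absence of translators, the dissipation is much larger than the error. This is a contradiction.

Steps (D) and (E) do not use the Lagrangian condition. No step uses a primitive of the Liouville form or a real lift of $\theta$.

Working with the closed class of all limit flows, and comparing their densities, follows White [19]. Step (C) is related to Neves' volume bound for almost calibrated Lagrangians [17]. Step (E) refines the rigidity case of Huisken's formula, which also enters [14].

Sections 2 and 3.1 collect standard material. The new results are in §3.2 and §4.

## 2. Mean curvature flow

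### 2.1. Ancient flows, limit flows and solitons

**Definition 2.1.** An *ancient flow* $\mathcal L$ is a smooth family of immersions $F:L\times(-\infty,0]\to\mathbb R^n$ of a connected $m$-manifold, with $\partial_tF=H$. We require $F$ to be proper on compact time intervals, and to have *bounded area ratios*:
$$\operatorname{vol}F_t^{-1}(B(y,s))\le C_0s^m\qquad\text{for all }y,s,t.$$

We regard $\mathcal L$ as the spacetime $L\times(-\infty,0]$, with functions $x=F$ and $t$. Integrals over time slices count multiplicity, and $\iint$ denotes integration against $d{\rm vol}\,dt$. For $z$ in $\mathcal L$ or in $\mathbb R^n\times\mathbb R$, set
$$P(z,s)=\{|x-x(z)|\le s,\ |t-t(z)|\le s^2\},\qquad P^-(z,s)=P(z,s)\cap\{t\le t(z)\}.$$

A *rescaling* is a spacetime translation followed by a parabolic dilation. A *limit flow* of $\mathcal L$ is a **non-flat** ancient flow that is a pointed $C^\infty_{\rm loc}$ limit of rescalings of $\mathcal L$. We call $\mathcal L$ *normalized* if $|A|\le2$, and $|A|(o)=1$ at a point $o$ with $x(o)=0$ and $t(o)=0$.

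A *soliton* is a flow of one of three kinds:

- a *shrinker*, with $H=-(x-x_0)^\perp/2(t_0-t)$;
- a static flow, with $H=0$;
- a *translator*, with $H=a^\perp\not\equiv0$ for a constant vector $a$.

By a diagonal argument, a limit flow of a limit flow of $\mathcal L$ is a limit flow of $\mathcal L$. We use three standard facts about flows of bounded curvature; see [4, 8, 20].

**(F1) Point selection.** If $Q=|A|(z)>0$ and $K>0$, there is $z'\in P^-(z,2K/Q)$ with $Q'=|A|(z')\ge Q$ and $|A|\le2Q'$ on $P^-(z',K/Q')$. To find it, move repeatedly to a point violating the last inequality. If $K\to\infty$ along a sequence, the rescalings by $Q'$ about $z'$ subconverge to a normalized limit flow.

**(F2) Smooth compactness.** Rescalings with locally uniformly bounded curvature on $\mathbb R^n\times(-\infty,t_0)$, where $t_0\le\infty$, subconverge smoothly there to a properly immersed flow, possibly disconnected. If the limit satisfies a soliton equation, each non-flat component gives a soliton limit flow.

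**(F3) Weak compactness.** Any sequence of rescalings subconverges to an integral Brakke flow $(V_t)$. Spacetime integrals of compactly supported continuous functions of $x$, $t$ and the tangent plane converge. If the defect in the shrinker equation, or in the equation $H=a^\perp$, tends to zero in $L^2_{\rm loc}$, then $V_t$ moves by the corresponding dilations or translations.

### 2.2. The monotonicity formula

Let $\mathcal L$ have bounded curvature. Given a centre $z$, write $\tau=t(z)-t$ and
$$\rho_z=(4\pi\tau)^{-m/2}e^{-|x-x(z)|^2/4\tau},\qquad S_z=H+\frac{(x-x(z))^\perp}{2\tau}.$$
Huisken's formula [6, 4] states that, for $f$ with bounded derivatives up to second order,
$$\frac d{dt}\int f\rho_z=\int\big((\partial_t-\Delta)f-f|S_z|^2\big)\rho_z.\tag{2.1}$$
In particular, if $f\ge0$ and $z\in\mathcal L$, then
$$f(z)\le\int_{\tau=s^2}f\rho_z+\iint_{\tau\le s^2}\big((\partial_t-\Delta)f\big)\rho_z.\tag{2.2}$$

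The quantity $\Theta(z,s)=\int_{\tau=s^2}\rho_z$ increases with $s$ to a finite limit $\Theta(\mathcal L)$, which is independent of $z$. Moreover,
$$\iint_{\tau\ge s^2}|S_z|^2\rho_z=\Theta(\mathcal L)-\Theta(z,s).\tag{2.3}$$

We also have the standard inequalities
$$\iint_{P(z,s)}|H|^2\le Cs^m,\qquad(\partial_t-\Delta)|A|^2\le c_0|A|^4-2|\nabla A|^2.\tag{2.4}$$
The first of these and the area ratio bound control all Gaussian tails below.

### 2.3. Two inequalities on a time slice

**Lemma 2.2.** *There are $C,v_*>0$, depending only on $m$ and $C_0$, such that the following hold for every Lipschitz function $f$ on a time slice with values in $[0,1]$.*

**(a)** *If $B\subset\mathbb R^n$ is a ball of radius $\ell$, then*
$$\int_Bf^2\le C\operatorname{vol}(\{f>0\}\cap2B)^{2/m}\int_{2B}\big(|\nabla f|^2+|H|^2+\ell^{-2}f^2\big).$$

**(b)** *Let $z$ be a later centre, and put $b=(|x-x(z)|^2+\tau)^{1/2}/\tau$. If $\int_{\{f>0\}}\rho_z\le v_*$, then*
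$$\int f^2b^2\rho_z\le C\int\big(|\nabla f|^2+|H|^2+|S_z|^2\big)\rho_z.$$

*Proof.* For (a), multiply $f$ by a cutoff, apply the Michael–Simon inequality [16] to the square, and use Hölder's inequality.

For (b), scale so that $x(z)=0$ and $\tau=1$. The divergence theorem for $f^2\rho_zx$ gives
$$\tfrac12\int f^2|x|^2\rho_z=\int\big(mf^2+2f\langle\nabla f,x\rangle+f^2\langle x,S_z\rangle\big)\rho_z.$$
Hence
$$\int f^2|x|^2\rho_z\le C_1\int(f^2+|\nabla f|^2+|S_z|^2)\rho_z.$$
It remains to bound $\int f^2\rho_z$. Use this inequality on $\{|x|^2>2C_1\}$, and use (a) on the complementary ball. If $v_*$ is small, the resulting $f^2$ terms can be absorbed. ∎

## 3. Lagrangian mean curvature flow

### 3.1. The Lagrangian angle

Let $\Omega=dz_1\wedge\dots\wedge dz_m$ on $\mathbb C^m$. The *angle* $\theta\in\mathbb R/\pi\mathbb Z$ of a Lagrangian plane is defined by $\Omega(e_1,\dots,e_m)=\pm e^{i\theta}$, for an orthonormal basis $e_j$. A Lagrangian is *graded* if $\theta$ has a real lift, and *special Lagrangian* if $\theta$ is constant.

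Mean curvature flow preserves the Lagrangian condition in Kähler–Einstein manifolds [18]. In $\mathbb C^m$, or in any Calabi–Yau manifold,
$$H=J\nabla\theta,\qquad(\partial_t-\Delta)\theta=0.$$
Thus the static Lagrangian flows are the special Lagrangians.

For $g\in C^2(\mathbb R/\pi\mathbb Z)$ we have $(\partial_t-\Delta)g(\theta)=-g''(\theta)|H|^2$. Integration by parts gives, for $0\le\eta\in C^1_c(\mathbb C^m)$,
$$\Big|\frac d{dt}\int g(\theta)\eta\Big|\le C\|g\|_{C^2}\int\big(\eta|H|^2+|D\eta||H|\big).\tag{3.1}$$

### 3.2. An isoperimetric estimate

As time varies, a level set of $\theta$ sweeps out an $m$-dimensional cycle on which $\operatorname{Im}(e^{-i\theta}\Omega)$ has a sign. The next result is an isoperimetric inequality for these cycles.

**Proposition 3.1.** *Consider a rescaling of a Lagrangian ancient flow that is defined up to time $4$. Let $\chi\ge0$ be smooth on $\mathbb R/\pi\mathbb Z$. Suppose that $\{\theta\in\operatorname{supp}\chi\}\cap P(0,2)$ is covered by finitely many balls $P(z_k,r_k)$, with $\sum r_k^m=\epsilon\le1$. Then*
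$$\iint_{P(0,1)}\chi(\theta)|H|^2\le C(m,C_0,\chi)\,\epsilon^{1+1/m}.$$

*Proof.* Pass to the orientation cover, where $\theta$ is defined modulo $2\pi$. Since $\chi$ is $\pi$-periodic, $\chi(\theta)e^{-i\theta}$ has mean zero. It therefore has a bounded, $2\pi$-periodic primitive $\Phi(\theta)$.

The pullback of $\Omega$ to spacetime is $e^{i\theta}({\rm vol}+i\,dt\wedge\iota_{\nabla\theta}{\rm vol})$. Hence
$$d\Phi\wedge\Omega=\chi(\theta)\big(\partial_t\theta-i|H|^2\big)\,dt\wedge{\rm vol}.$$
Let $\eta\ge0$ be an ambient spacetime cutoff, equal to $1$ on $P(0,1)$ and supported inside $P(0,2)$. It suffices to bound $\int\eta\,d\Phi\wedge\Omega$.

The form $\Omega$ is a constant linear combination of forms $\pi^*{\rm vol}_{\mathbb R^m}$, where $\pi:\mathbb R^{2m}\to\mathbb R^m$ is a coordinate projection. Fix one such $\pi$. Choose a smooth $f:\mathbb R^m\to[0,1]$, equal to $1$ on the balls $B(\pi x(z_k),r_k)$, whose support has measure at most $C\epsilon$.

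Let $Y$ be the gradient of the Newtonian potential of $f$. Then $\operatorname{div}Y=f$, and
$$|Y(y)|\le C\int_{\operatorname{supp}f}|y-y'|^{1-m}dy'\le C\epsilon^{1/m}.$$
So $\beta=\pi^*(\iota_Y{\rm vol}_{\mathbb R^m})$ satisfies $|\beta|\le C\epsilon^{1/m}$ and $|d\beta|\le1$. Also $d\beta=\pi^*{\rm vol}_{\mathbb R^m}$ on the support of $\eta\,d\Phi$.

Let $\xi_k$ be a standard cutoff between $P(z_k,r_k)$ and $P(z_k,2r_k)$, and put $\xi=1-\prod(1-\xi_k)$. Applying Stokes' theorem twice gives
$$\Big|\int\eta\,d\Phi\wedge\pi^*{\rm vol}_{\mathbb R^m}\Big|=\Big|\int\xi\,d\Phi\wedge d\eta\wedge\beta\Big|=\Big|\int\Phi\,d(\xi\,d\eta\wedge\beta)\Big|.$$
The last integrand is at most a constant times
$$\epsilon^{1/m}\big(|\xi_t|+|D\xi|(1+|H|)\big)+\xi(1+|H|),$$
where the derivatives of $\xi$ are ambient.

In $P(z_k,2r_k)$ the flow has spacetime volume at most $Cr_k^{m+2}$, and $\iint|H|\le Cr_k^{m+1}$ by (2.4). The integral is therefore at most
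$$C\sum_k\big(\epsilon^{1/m}r_k^m+r_k^{m+1}\big)\le C\epsilon^{1+1/m}.\qquad∎$$

## 4. Blow-up theorems

We say that an ancient flow has *property* (R) if there is $\epsilon>0$ such that, for all $z\in\mathcal L$ and $s>0$ with $t(z)+s^2\le0$,
$$\iint_{P(z,s)}|H|^2<\epsilon s^m\quad\Longrightarrow\quad|A|(z)\le\frac1{\epsilon s}.\tag{R}$$
A normalized flow $\mathcal L$ is *extremal* if all its normalized limit flows $\mathcal L'$ have $\Theta(\mathcal L')=\Theta(\mathcal L)$.

The results of the introduction follow from the next two theorems. We prove the first in §4.1–§4.2 and the second in §4.3–§4.5.

**Theorem 4.1.** *An extremal Lagrangian flow with no soliton limit flow has property* (R).

**Theorem 4.2.** *A normalized ancient flow in $\mathbb R^n$ with property* (R) *has a limit flow that is a shrinker or a translator.*

### 4.1. Extremal flows

Throughout §4.1–§4.2, $\mathcal L$ satisfies the hypotheses of Theorem 4.1. Define the *curvature scale*
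$$r(z)=\sup\{s:|A|\le1/s\text{ on }P^-(z,s)\}.$$
It is finite, because by (2.4) a flow that is flat at one time stays flat.

**Lemma 4.3.** *For every $\delta>0$ there is $K$ such that, for all $z\in\mathcal L$,*
$$\iint_{\tau\ge K^2r(z)^2}|S_z|^2\rho_z\le\delta.$$

*Proof.* By (2.3), it suffices to show that $\Theta(z_i,ir_i)\to\Theta(\mathcal L)$ for any sequence $z_i$, where $r_i=r(z_i)$.

Some point of $P^-(z_i,2r_i)$ has $|A|\ge1/(2r_i)$. Apply (F1) there with $K=\sqrt i$. This gives points $z_i'\in P^-(z_i,6\sqrt i\,r_i)$ with $|A|(z_i')\ge1/(2r_i)$, along which the rescalings subconverge to a normalized limit flow.

That flow has density $\Theta(\mathcal L)$, so $\Theta(z_i',ir_i/2)\to\Theta(\mathcal L)$ by monotonicity. Finally, at time $t(z_i)-i^2r_i^2$ the kernels $\rho_{z_i}$ and $\rho_{z_i'}$ differ by $o(1)$ in $L^1$. ∎

**Lemma 4.4.** *Suppose rescalings of $\mathcal L$ contain points converging to $(x_0,t_0)$ at which $|A|\to\infty$. Then $H\to0$ in $L^2_{\rm loc}(\{t<t_0\})$.*

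*Proof.* Take $(x_0,t_0)=(0,0)$, and pass to subsequences freely. Lemma 4.3 gives $2tH-x^\perp\to0$ for $t<0$.

If the curvature is locally bounded on $\{t<0\}$, the limit is a smooth shrinker. It is flat by hypothesis, and the lemma follows.

Otherwise the curvature blows up at some $(x_1,t_1)$ with $t_1<0$. Then also $2(t-t_1)H-(x-x_1)^\perp\to0$ for $t<t_1$. Eliminating $H$ shows that $(t_1x-tx_1)^\perp=0$ on the weak limit $V_t$, for almost every $t<t_1$.

Since $V_t$ is self-similar, $(t_1x+|t|^{1/2}x_1)^\perp=0$ on $V_{-1}$ for all these $t$. Hence $x^\perp=0$ on $V_{-1}$, and so on $V_t$ for all $t<0$. By (F3) we get $x^\perp\to0$, and therefore $H\to0$. ∎

**Lemma 4.5.** *Given $K,\delta>0$, there are $K',c>0$ with the following property. If $|a|\le1/\ell$ and $P(z,K'\ell)\subset\{t\le0\}$, then*
$$\iint_{P(z,K\ell)}|H|^2\ge\delta\ell^m\quad\Longrightarrow\quad\iint_{P(z,K'\ell)}|H-a^\perp|^2\ge c\ell^m.$$

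*Proof.* If not, there are a vector $a$ and rescalings such that $H-a^\perp\to0$ in $L^2_{\rm loc}(\mathbb C^m\times\mathbb R)$, while $\iint_{P(0,K)}|H|^2\ge\delta$.

The curvature cannot be locally bounded, since (F2) would give a translator limit flow. So by Lemma 4.4, $H\to0$ before some time $t_0$. Thus $a^\perp=0$ on $V_t$ for $t<t_0$. Since $V_t$ moves by translation, this holds for all $t$. Hence $H\to0$ on all of spacetime, a contradiction. ∎

### 4.2. Proof of Theorem 4.1

Suppose (R) fails. Then it fails at some $z_i,s_i$ with constants $\epsilon_i\to0$. Rescale about $z_i$ so that $\epsilon_i^{1/2m}s_i$ becomes the unit of length. We obtain flows $\mathcal L_i$, defined up to times tending to $+\infty$, with
$$H\to0\ \text{ in }L^2_{\rm loc}(\mathbb C^m\times\mathbb R),\qquad|A|(z_i)\to\infty,\qquad(x,t)(z_i)=(0,0).\tag{4.1}$$

**Lemma 4.6.** *After passing to a subsequence, there is a finite set $\mathcal A\subset\mathbb R/\pi\mathbb Z$ with the following property. For each $\alpha>0$, the volume of $\{\operatorname{dist}(\theta,\mathcal A)\ge\alpha\}$ in any fixed ball tends to zero, locally uniformly in $t$.*

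*Proof.* By (3.1) and (4.1), the joint distributions of $(x,\theta)$ subconverge, locally uniformly in $t$, to a measure independent of $t$. Let $\nu$ be its $\theta$-marginal after weighting by $(4\pi)^{-m/2}e^{-|x|^2/4}$.

By (4.1) and Lemma 4.3, there are times tending to $-1$ at which $\int(|H|^2+|S_{z_i}|^2)\rho_{z_i}\to0$. At those times, apply Lemma 2.2(b) to bump functions of $\theta$. It follows that a closed arc of $\nu$-measure less than $v_*$ has no mass in its interior.

So every point of $\mathcal A=\operatorname{supp}\nu$ has mass at least $v_*$, and $\mathcal A$ is finite. ∎

Call the components of the complement of $\mathcal A$ *gaps*. Fix $\alpha>0$ such that every gap is longer than $8\alpha$, and put
$$E_k=\{\operatorname{dist}(\theta,\mathcal A)\ge k\alpha\}.$$
Choose two functions on $\mathbb R/\pi\mathbb Z$ as follows.

- The function $g_1$ equals $\operatorname{dist}(\cdot,\mathcal A)$ where this is at most $3\alpha$. It is smooth and concave on each gap, with $g_1''<0$ at the midpoint.
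- The function $g_2$ is smooth. It equals $\frac12\operatorname{dist}(\cdot,\mathcal A)^2$ where the distance is at most $3\alpha$, and is positive elsewhere.

Set $\chi=-g_1''$ on the gaps and $\chi=0$ on $\mathcal A$. Then $\chi\ge0$ is smooth, and $g_1\ge3\alpha$ on its support. From now on, constants may depend on these choices.

The next lemma shows that the same set $\mathcal A$ describes the angle at all scales above the curvature scale.

**Lemma 4.7.** *For every $\delta>0$ there is $K_0$ such that, for all large $i$ and all $z\in\mathcal L_i\cap P(0,1)$,*
$$v(\tau):=\int g_2(\theta)\rho_z\le\delta\qquad\text{whenever }K_0^2r(z)^2\le\tau\le2.$$

*Proof.* We may assume $\delta$ is small. Translate so that $x(z)=0$, drop the subscript $z$, and let $b$ be as in Lemma 2.2(b). Terms written $o(1)$ tend to zero as $i\to\infty$, uniformly in $z$. By Lemma 4.6 and (4.1), both $v$ and $\iint|H|^2\rho$ are $o(1)$ over $1\le\tau\le2$.

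Suppose $v\le\delta$ on $[\tau_1,2]$, where $K_0^2r(z)^2\le\tau_1\le1$. Put
$$M=\iint_{\tau_1\le\tau\le1}|H|^2\rho,\qquad D=\iint_{\tau\ge\tau_1/2}|S|^2\rho,$$
$$Y_1=\iint_{E_1,\ \tau_1\le\tau\le2}b^2\rho,\qquad Y_3=\iint_{E_3,\ \tau_1\le\tau\le1}b^2\rho.$$

Apply (2.1) to $g_2(\theta)$. Since $g_2''=1$ off $E_3$ and $|H|^2\le2|S|^2+b^2$, we get
$$M\le C(D+Y_3)+o(1),\qquad v(\tau_1)\le CM+o(1).\tag{4.2}$$
For small $\delta$, the set $E_{1/2}$ has $\rho$-measure at most $v_*$ on each of these slices. Lemma 2.2(b), applied to a function of $\theta$ that is $1$ on $E_1$ and $0$ off $E_{1/2}$, gives
$$Y_1\le C(M+D)+o(1).\tag{4.3}$$

We claim that for each $\lambda>0$, once $\delta$ is small enough,
$$Y_3\le C\lambda(M+Y_1)+C_\lambda D,\tag{4.4}$$
where $C$ is independent of $\lambda$.

Put $\ell=1/(20b)$. On the spatial ball $B(x,4\ell)$, both $b$ and $\rho$ vary by bounded factors. Call a point *light* if, on its time slice,
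$$\operatorname{vol}(E_2\cap B(x,2\ell))\le\lambda^{m/2}\ell^m,$$
and *heavy* otherwise.

*Light points.* On each slice, cover them by balls $B(x,\ell)$, centred at light points, whose doubles have bounded overlap. Apply Lemma 2.2(a) to a function of $\theta$ that is $1$ on $E_3$ and $0$ off $E_2$. This bounds their contribution to $Y_3$ by $C\lambda(M+Y_1)$.

*Heavy points.* We choose constants in the order $K$, $\delta'$, $K'$, $I_0$, and then take $\delta$ small. Since $v\le\delta$, every heavy point $q$ then has $|x|^2\ge I_0\tau$. Consequently, on $P(q,K'\ell)$ the quantities $b$, $\tau$ and $x/\tau$ are constant up to a relative error $O(K'^2/I_0)$, and $\partial_\tau\log\rho\ge b^2/8$.

Cover the heavy points by balls $P(q,\ell(q))$, with $q$ heavy, such that the balls $P(q,\ell(q)/5)$ are disjoint. Each contributes at most $C\ell^m\rho(q)$ to $Y_3$. There are two cases.

First suppose that $\iint_{P(q,K\ell)}|H|^2\le\delta'\ell^m$. If $\delta'$ is small in terms of $K$ and $\lambda$, then (3.1) gives
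$$\operatorname{vol}(E_1\cap B(x(q),3\ell))\ge\tfrac12\lambda^{m/2}\ell^m$$
at all times in $[t(q)-K^2\ell^2,t(q)]$. On this ball, during the earliest subinterval of length $\ell^2$, we have $\rho\ge ce^{cK^2}\rho(q)$. These earlier boxes overlap at most $CK^2$ times. The total contribution of such $q$ is therefore at most
$$C\lambda^{-m/2}K^2e^{-cK^2}Y_1.$$
This is at most $\lambda Y_1$ when $K$ is large.

In the remaining case, take $K'$ from Lemma 4.5, and apply that lemma with $a=-x(q)/2\tau(q)$. For $I_0$ large it gives $\iint_{P(q,K'\ell)}|S|^2\ge c\ell^m$. The overlap of these balls, and the variation of $\rho$ on them, are bounded in terms of $K'$. So these $q$ contribute at most $C_\lambda D$. This proves (4.4).

Now fix $\lambda$ small. Combining (4.2)–(4.4) gives
$$v(\tau_1)\le CD+o(1),$$
with $C$ independent of $\delta$ and $\tau_1$. By Lemma 4.3, the right side is less than $\delta/2$ when $K_0$ and $i$ are large. Continuity in $\tau_1$ completes the proof. ∎

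Define the set $G=\{\theta\in\operatorname{supp}\chi\}\subset\mathcal L_i$ and the measure $\mu=\chi(\theta)|H|^2\,d{\rm vol}\,dt$.

**Lemma 4.8.**

**(a)** *As $i\to\infty$, $r(z)\to0$ uniformly on $G\cap P(0,1)$.*

**(b)** *There are $K,c>0$ such that, for large $i$ and all $z\in G\cap P(0,1)$, we have $\mu(P(z,Kr(z)))\ge c\,r(z)^m$.*

**(c)** *For large $i$ in a subsequence, $G$ meets $P(0,\frac14)$.*

*Proof.* (a) We have $|\nabla\theta|\le\sqrt m/r(z)$ on $P^-(z,r(z))$. So a lower bound for $r(z)$ would give $E_2$ a definite volume near $z$, contrary to Lemma 4.6.

(b) Write $r=r(z)$. Since $g_1^2\le Cg_2$, Lemma 4.7 gives $K_0$ such that $\int g_1(\theta)\rho_z\le\alpha$ at $\tau=K_0^2r^2$. Apply (2.2) to $g_1(\theta)$, after smoothing its convex corners. This gives
$$\int_{\tau\le K_0^2r^2}\rho_z\,d\mu\ge2\alpha.$$
Use (2.4), together with the bound $|H|\le\sqrt m/r$ on $P^-(z,r)$. If $\sigma$ is small and $K$ is large, the regions $\{\tau\le\sigma^2r^2\}$ and $\{|x-x(z)|\ge Kr\}$ together contribute at most $\alpha$. On the remaining region $\rho_z\le C(\sigma r)^{-m}$, which proves (b).

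(c) Apply (F1) at $z_i$, with $K\to\infty$ slowly. We obtain a normalized limit flow $\mathcal L'$, based at points tending to $(0,0)$. By Lemma 4.7, $\int g_2(\theta)\rho_o\to0$ on $\mathcal L'$ as $\tau\to\infty$.

Suppose $\theta$ omits the midpoints of all gaps on $\mathcal L'$. As $\mathcal L'$ is connected, $\theta$ then takes values in an arc containing just one $\vartheta\in\mathcal A$. So $\theta-\vartheta$ is a bounded real solution of the heat equation, with $(\theta-\vartheta)^2\le Cg_2(\theta)$. Now (2.2) gives $\theta\equiv\vartheta$, so $\mathcal L'$ is a soliton. This contradicts our hypothesis.

Hence $\theta$ takes a midpoint value on $\mathcal L'$. Since $\chi>0$ there, (c) follows. ∎

We now finish the proof of Theorem 4.1. Take $z_0\in G\cap P(0,\frac14)$, and put
$$e(s)=s^{-m}\mu(P(z_0,s)).$$
Fix a small $\epsilon<cK^{-m}$. By Lemma 4.8(b), there is a largest $s\le\frac12$ with $e(s)\ge\epsilon$. By (4.1), this $s$ tends to zero as $i\to\infty$.

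For $z\in G\cap P(z_0,2s)$, Lemma 4.8 and the maximality of $s$ give
$$c\,r(z)^m\le\mu\big(P(z_0,2s+Kr(z))\big)\le\epsilon\,(2s+Kr(z))^m.$$
So $Kr(z)\le s$, provided $\epsilon$ is small.

By Vitali's lemma, there are finitely many disjoint balls $P(z,Kr(z))\subset P(z_0,3s)$ whose fivefold enlargements cover $G\cap P(z_0,2s)$. They satisfy
$$\sum r(z)^m\le C\mu(P(z_0,3s))\le C\epsilon s^m.$$
Proposition 3.1, applied at scale $s$, now gives
$$\epsilon\le e(s)\le C\epsilon^{1+1/m},$$
with $C$ independent of $\epsilon$. This is false for small $\epsilon$. ∎

### 4.3. Sheets in the far past

We turn to Theorem 4.2. Let $\mathcal L$ be normalized with property (R). Suppose, for a contradiction, that no limit flow is a shrinker or a translator.

We first note a consequence of (R). Suppose that along some rescalings $H-Y^\perp\to0$ in $L^2_{\rm loc}$, where $Y$ is a locally bounded vector field. Then
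$$\iint_{P(z,s)}|H|^2\le Cs^{m+2}+o(1).$$
Applying (R) with a small fixed $s$ shows that the curvature is locally uniformly bounded.

**Lemma 4.9.**

**(a)** *If $R_i\to\infty$, the rescalings by $R_i^{-1}$ about $o$ subconverge smoothly on $\{t<0\}$ to $N=\Theta(\mathcal L)$ planes through $0$, counted with multiplicity.*

**(b)** *For each $\eta>0$ there are $K_1,c>0$ such that, if $\ell|A|(z)\ge\eta$, $|a|\le4/\ell$ and $P(z,K_1\ell)\subset\{t\le0\}$, then*
$$\iint_{P(z,K_1\ell)}|H-a^\perp|^2\ge c\ell^m.$$

*Proof.* (a) By (2.3) and the observation above, the rescalings subconverge smoothly to a shrinker. Each component is flat by hypothesis.

(b) Otherwise the same observation gives a smooth limit on $\mathbb R^n\times\mathbb R$, with $H=a^\perp$ and with $|A|\ge\eta$ somewhere. If $H\equiv0$ on this limit, then (R) at large scales forces $A\equiv0$. So some component is a translator, a contradiction. ∎

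Put $\kappa=1/(2c_0)$, and define
$$\Lambda(R)=\inf\big\{|x|/|t|^{1/2}:\ t\le-R^2,\ |t||A|^2\ge\kappa\big\}.$$
This is non-decreasing in $R$. By Lemma 4.9(a), it tends to infinity.

**Lemma 4.10.** *For large $R$ we have $\Lambda(R)\le CR$. Moreover, on $\{t\le-R^2,\ |x|^2\le\Lambda(R)^2|t|\}$,*
$$|t||A|^2\le\kappa\exp\Big(\frac{|x|^2/|t|-\Lambda(R)^2}{4m}\Big).\tag{4.5}$$

*Proof.* Take any finite $\Lambda\le\Lambda(R)$, and work in the corresponding region. There, $|t|^{1/2}|A|^2$ is a subsolution of the heat equation, by (2.4).

Let $\psi=|t|^{-1/2}e^{|x|^2/4m|t|}$. Since $(\partial_t-\Delta)|x|^2=-2m$, we have
$$\frac{(\partial_t-\Delta)\psi}{\psi}\ge\frac1{4m}\Big(1-\frac1m\Big)\frac{|x|^2}{t^2}\ge0.$$
The maximum principle on $\{t\ge-T\}$ gives
$$|t|^{1/2}|A|^2\le\kappa e^{-\Lambda^2/4m}\psi+\kappa T^{-1/2}.$$
Letting $T\to\infty$ proves (4.5) with $\Lambda$ in place of $\Lambda(R)$.

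Since $|A|\le2$, the function $e^{-4c_0t}|A|^2$ is a subsolution everywhere. Apply (2.2) to it at $o$ with $s=R$, splitting the integral at $|x|=\Lambda R/2$. This gives $1\le Ce^{4c_0R^2-c\Lambda^2}$, so $\Lambda\le CR$. ∎

It follows that there is a sequence $R\to\infty$ with $\Lambda(2R)\le3\Lambda(R)$. We work far out along this sequence, write $\Lambda=\Lambda(R)$, and rescale so that $R=1$. Constants $C,c>0$ are independent of $R$, and $o(1)$ refers to $R\to\infty$. From now on,
$$\tau=-1-t,\qquad I=|x|^2/4\tau,\qquad\ell=\sqrt\tau/\Lambda.$$
The inequality $\Lambda(2R)\le3\Lambda$ provides a point $z^\sharp\in\mathcal L$ with
$$\tau\ge3,\qquad\Lambda^2/4\le I\le4\Lambda^2,\qquad\ell|A|\ge c/\Lambda.\tag{4.6}$$

By Lemma 4.9(a), the slice $t=-1$ consists near the origin of $N$ nearly flat discs. Let $y_j$ be the point of the $j$th disc closest to the origin. Then $|y_j|=o(1)$.

**Lemma 4.11.** *There are disjoint open sets $U_1,\dots,U_N\subset L$, with $U_j$ containing the $j$th disc, with the following property. If $z=(p,t)$ has $t\le-1$ and $|x|\le\frac14\Lambda|t|^{1/2}$, then for some $j$,*
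$$p\in U_j\qquad\text{and}\qquad|\langle x(z),y_j\rangle|\le C|y_j||t|.\tag{4.7}$$

*Proof.* Let $Z_t\subset L$ be the set where $|x|<\frac12\Lambda|t|^{1/2}$ at time $t$. By (4.5), $|A|\le e^{-c\Lambda^2}|t|^{-1/2}$ on $Z_t$. Hence $Z_t$ increases as $t$ decreases. After decreasing $c$, points of $Z_t$ move by at most $e^{-c\Lambda^2}|t|^{1/2}$ between the times $\Lambda^4t$ and $t$.

Call a component of $Z_t$ a *sheet* if it meets $\{|x|\le\frac14\Lambda|t|^{1/2}\}$. Each sheet is a graph over a domain in an affine plane, with height at most $e^{-c\Lambda^2}|t|^{1/2}$.

Distinct sheets at time $t$ lie in distinct sheets at each time $t'\in[\Lambda^4t,t]$. Otherwise, take a point of each in the smaller ball at time $t$. At time $t'$ these points are joined by a nearly straight path in one sheet. Flowing that path forward joins them in $Z_t$, a contradiction.

At time $t'=\Lambda^4t$, all these sheets meet $B(0,|t'|^{1/2})$. So there are at most $N$ of them, by Lemma 4.9(a). Starting from $t=-1$ and iterating, we find exactly $N$ sheets $D_j(t)$ at each time, increasing as $t$ decreases. Put $U_j=\bigcup_tD_j(t)$.

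If $|t|\ge\Lambda^2$, the inequality in (4.7) follows from $|x|\le|t|$. If $|t|\le\Lambda^2$, the estimates above put $D_j(t)$ within distance $1$ of the affine tangent plane of $D_j(-1)$ at $y_j$. On that plane $\langle x,y_j\rangle=|y_j|^2$, and the inequality follows again. ∎

### 4.4. Shadows of curved points

We extend (4.7) to the points that are not strongly influenced by an earlier point of high curvature.

Use the coordinates
$$\mathbf X=(\Lambda x/\sqrt\tau,\ \Lambda^2\log\tau)\in\mathbb R^{n+1}.$$
Where $I\le20\Lambda^2$, unit balls in these coordinates are comparable to parabolic balls of radius $\ell$, and $I$ is uniformly Lipschitz in $\mathbf X$. In that region, any function $f$ whose first two $\mathbf X$-derivatives are bounded satisfies
$$|\nabla f|\le C\ell^{-1},\qquad|(\partial_t-\Delta)f|\le C\ell^{-2}.\tag{4.8}$$

Fix a small constant $\gamma>0$, and then much smaller constants $\beta,\eta>0$. Define
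$$\Sigma=\{\tau>0,\ \Lambda^2/100\le I\le16\Lambda^2\},\qquad\mathcal S=\{z\in\mathcal L\cap\Sigma:\ell|A|\ge\eta\}.$$
Points of $\mathcal S$ have $|x|^2\ge\Lambda^2|t|$, by the definition of $\Lambda$, and hence $\tau\ge1/64$. By Lemma 4.9(a), $\mathcal S$ is compact. Put
$$d(z,z')=\big(1+|\mathbf X(z)-\mathbf X(z')|^2\big)^{1/2},$$
$$\Gamma(z,z')=\gamma\big(I(z')-I(z)\big)+\beta\,d(z,z'),\qquad\Gamma_*(z)=\inf_{z'\in\mathcal S}\Gamma(z,z').$$
We think of $\{\Gamma(\cdot,z')\le K\}$ as the shadow of $z'$.

**Lemma 4.12.** *If $z\in\mathcal L\cap\Sigma$ and $I(z)\le15\Lambda^2$, then*
$$\min(\ell|A|,\eta)(z)\le\max\big(\eta e^{-\Gamma_*(z)},\ e^{-c\Lambda^2}\big).$$

*Proof.* We may assume $A(z)\ne0$. On $\mathcal L\cap\Sigma$, consider
$$w=\log\min(\ell|A|,\eta)-\Gamma(z,\cdot).$$
This tends to $-\infty$ as $\tau\to0$ or $\tau\to\infty$, so it attains a maximum.

Suppose the maximum is interior and lies outside $\mathcal S$. There $\nabla\log|A|=\nabla\Gamma$. We have
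$$|\nabla I|^2\le\frac I\tau,\qquad(\partial_t-\Delta)I=\frac{I-m/2}\tau,\qquad\frac I\tau\ge\frac1{100\ell^2}.$$
By (2.4), also $(\partial_t-\Delta)\log|A|\le c_0|A|^2+|\nabla\log|A||^2$. Together with (4.8) and $\partial_t\log\ell<0$, these give
$$0\le(\partial_t-\Delta)w\le C(\eta^2+\beta)\ell^{-2}-(\gamma-2\gamma^2)\frac I\tau+\frac{\gamma m}{2\tau}<0,$$
a contradiction.

So the maximum lies in $\mathcal S$ or on the boundary of $\Sigma$.

- On $\mathcal S$, we have $w\le\log\eta-\Gamma_*(z)$.
- On $\{I=16\Lambda^2\}$, we have $w\le-\gamma\Lambda^2$.
- On $\{I=\Lambda^2/100\}$, estimate (4.5) gives $w\le-c_1\Lambda^2+15\gamma\Lambda^2$, where $c_1>0$ depends only on $m$. We take $\gamma\le c_1/30$.

Finally, $\Gamma(z,z)=\beta$, so comparing $w(z)$ with the maximum loses a factor $e^\beta$. To remove it, replace $d$ by $d-1$ in the definition of $\Gamma$. This changes none of the derivative estimates, and we use this normalization of $\Gamma$ in the statement and from now on. ∎

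**Lemma 4.13.** *If $z=(p,t)\in\mathcal L$ has $\tau>0$, $I\le14\Lambda^2$ and $\Gamma_*(z)\ge1$, then (4.7) holds for some $j$.*

*Proof.* If $I\le\Lambda^2/100$, this is Lemma 4.11. Otherwise follow $p$ backwards in time, using the parameter $\sigma=\Lambda^2\log(\tau/\tau(z))$.

As long as the trajectory lies in $\Sigma\cap\{I\le15\Lambda^2\}$ and $\Gamma_*>0$, Lemma 4.12 gives $|H|\le\sqrt m\,\eta/\ell$. Therefore
$$\frac{dI}{d\sigma}\le-\frac I{\Lambda^2}+C\eta\le-\frac1{200},\qquad\Big|\frac{d\mathbf X}{d\sigma}\Big|\le C.$$
Since $\beta\ll\gamma$, the function $\Gamma_*$ increases at a rate of at least $\gamma/400$. These conditions therefore persist until the trajectory reaches $\{I=\Lambda^2/100\}$.

This happens at some $\sigma\le C\Lambda^2$, so $\tau$ has grown by a bounded factor. By Lemma 4.12, the distance travelled is at most
$$C\ell(z)\int_0^{C\Lambda^2}\big(e^{-\gamma\sigma/400}+e^{-c\Lambda^2}\big)d\sigma\le C\ell(z).$$
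Lemma 4.11, applied at the endpoint, now gives (4.7) at $z$. ∎

### 4.5. Proof of Theorem 4.2

Choose a maximal subset $\{z_k\}\subset\mathcal S$ whose $\mathbf X$-coordinates are pairwise at least $1$ apart. It is finite. Put
$$W=\Lambda^{-m}\sum_ke^{-I(z_k)}.$$
By (4.6) and Lemma 4.12, $\Gamma_*(z^\sharp)\le C\log\Lambda$. So some point of $\mathcal S$ has $I\le4\Lambda^2+C\log\Lambda$, and
$$W\ge e^{-5\Lambda^2}.\tag{4.9}$$

**The cutoff.** Take $K_1$ from Lemma 4.9(b). Fix $K\ge1$ so large that the ambient set
$$\mathcal B=\{\tau>0,\ I\le17\Lambda^2,\ \Gamma_*\le K\}$$
contains every ball $P(z_k,K_1\ell(z_k))$. Let $\mathcal B'$ be its unit neighbourhood in the coordinates $\mathbf X$.

For each $z\in\mathcal B'$ there is $k$ with
$$I(z)\ge I(z_k)+(\beta/\gamma)\,d(z,z_k)-C.$$
In particular $d(z,z_k)\le C\Lambda^2$, so $\tau\ge c$ on $\mathcal B'$.

Let $\rho_0$ be the kernel centred at $(0,-1)$. By the area ratio bound, a unit $\mathbf X$-cube meeting $\mathcal B'$ contributes at most $C\Lambda^{-m}e^{-I}$ to $\iint\ell^{-2}\rho_0$. Summing over cubes, and using the exponential decay in $d(z,z_k)$, gives
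$$\iint_{\mathcal B'}\ell^{-2}\rho_0\le CW.\tag{4.10}$$

Choose two ambient cutoffs with values in $[0,1]$.

- Let $\zeta'$ vanish on $\mathcal B$ and equal $1$ outside $\mathcal B'$, with bounded first and second $\mathbf X$-derivatives.
- With $\tau_0=10^{-3}$, let $\zeta''$ be a fixed smooth function of $|x|^2/(\Lambda^2(\tau+\tau_0))$. It equals $1$ where this ratio is at most $24$, and $0$ where it is at least $28$.

Put $\zeta=\zeta'\zeta''$. Then (4.7) holds on the support of $\zeta$. For $\tau\le\tau_0$ this follows from Lemma 4.11, and for $\tau\ge\tau_0$ from Lemma 4.13. Hence
$$\zeta_0=1-\zeta,\qquad\zeta_j=\zeta\,\mathbf 1_{U_j}\quad(1\le j\le N)$$
is a smooth partition of unity on $\mathcal L\cap\{\tau>0\}$.

**The monotonicity formula.** For $j\ge1$, let $\rho_j$ be the kernel centred at $(y_j,-1)$. Let $S_j$, for $0\le j\le N$, be the corresponding shrinker defects. Consider
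$$\mathcal F(\tau)=\sum_{j=0}^N\int\zeta_j\rho_j.$$

As $\tau\to0$, we have $\liminf\mathcal F\ge N$, because $y_j$ lies on the $j$th disc and $\zeta_j=1$ there. As $\tau\to\infty$, we have $\int|\rho_j-\rho_0|\to0$, so $\mathcal F\to\Theta(\mathcal L)=N$.

Integrate (2.1) for each term, and use $\sum\zeta_j=1$. We obtain
$$\iint\zeta_0|S_0|^2\rho_0\le\sum_{j=1}^N\iint\big|(\partial_t-\Delta)\zeta_j\big|\,|\rho_j-\rho_0|.\tag{4.11}$$

**The left side.** On $P(z_k,K_1\ell(z_k))$ we have $\zeta_0=1$, and $\rho_0$ is comparable to $\rho_0(z_k)$. On the same ball, $-x/2\tau$ is within $o(1)/\ell$ of a constant vector of length at most $4/\ell$. These balls have bounded overlap. So Lemma 4.9(b) shows that the left side of (4.11) is at least $cW$.

**The right side.** On $\mathcal B'\cap\operatorname{supp}\zeta_j$, we have $\tau\ge c$, and (4.7) gives
$$\Big|\log\frac{\rho_j}{\rho_0}\Big|=\frac{\big|2\langle x,y_j\rangle-|y_j|^2\big|}{4\tau}\le C|y_j|=o(1).$$
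By (4.8) and (4.10), this region contributes $o(1)W$.

Outside $\mathcal B'$, only derivatives of $\zeta''$ appear. Where they are non-zero,
$$24\Lambda^2(\tau+\tau_0)\le|x|^2\le28\Lambda^2(\tau+\tau_0),$$
and there
$$|(\partial_t-\Delta)\zeta''|\le\frac C{\tau+\tau_0},\qquad|\rho_j-\rho_0|\le\frac{C|x|}{\tau^{1+m/2}}\,e^{-(|x|-1)^2/4\tau}.$$
By the area ratio bound, each time slice contributes at most $(\tau+\tau_0)^{-3/2}e^{-11\Lambda^2/2}$.

Thus (4.11) gives
$$cW\le o(1)W+Ce^{-11\Lambda^2/2}.$$
For large $R$ this contradicts (4.9). ∎

### 4.6. Proofs of Theorems 1.1 and 1.2

*Proof of Theorem 1.2.* Rescale about a point where $|A|$ is at least half its supremum, and discard later times. The flow is then normalized. If it has property (R), Theorem 4.2 gives (i). Otherwise the rescaling used to obtain (4.1) gives (ii).

Now let $\mathcal L$ be Lagrangian, and suppose it has no soliton limit flow. Its normalized limit flows form a non-empty family that is sequentially compact under pointed smooth convergence. The density $\Theta=\sup_s\Theta(o,s)$ is lower semicontinuous on this family, so it attains its minimum at some $\mathcal L_*$.

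Density cannot increase on passing to a limit flow, so $\mathcal L_*$ is extremal. It has no soliton limit flow, so it has property (R) by Theorem 4.1. Theorem 4.2 now gives a contradiction. ∎

*Proof of Theorem 1.1.* Choose points tending to $(x_0,T)$ at which $|A|\to\infty$. Apply the point selection (F1) in $X$, with $K\to\infty$ slowly enough that the selected points still tend to $(x_0,T)$.

The local monotonicity formula bounds the area ratios near $(x_0,T)$; see [4, 20]. So the rescaled flows subconverge to a normalized Lagrangian ancient flow in $T_{x_0}X\cong\mathbb C^m$. By Theorem 1.2, this has a limit flow that is a shrinker, a special Lagrangian or a translator. A diagonal sequence realizes that soliton as a limit of rescalings of $F$.

Finally, suppose $L$ is graded. By the maximum principle, $\theta$ is a bounded real function on the original flow, and hence on the limit. On a shrinker with $H=-x^\perp/2$, the heat equation for $\theta$ becomes
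$$\Delta\theta=\tfrac12\langle x,\nabla\theta\rangle.$$
Testing this against $\theta e^{-|x|^2/4}$ gives $H=0$, and therefore $x^\perp=0$. A connected, smooth, properly immersed cone is a plane. So the non-flat limit cannot be a shrinker. ∎
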